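# One-dimensional long-range percolation: the critical threshold at the two ends of the long-range regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bond percolation on a chain in which sites at distance $r$ are joined with probability $C/r^{1+\sigma}$, and we determine the threshold $C_c(\sigma)$ at both ends of the interval $0<\sigma<1$. As $\sigma\to1$ we prove that $1-C_c\sim a_*\sqrt{1-\sigma}$, where $a_*\approx1.028$ is fixed by a separatrix of the Kosterlitz–Cardy renormalization flow. The proof derives this flow from the lattice model with controlled errors. As $\sigma\to0$ we prove that $C_c$ has an asymptotic expansion to all orders, and we compute its first four terms. Both results are compared with published Monte Carlo values.

## I. Introduction

A chain with bonds of bounded length has no percolation transition, but a power-law tail $C/r^{1+\sigma}$ can produce one [1,2]. For $0<\sigma<1$ the threshold satisfies $0<C_c<1$ [2,3], while for $\sigma=1$ no $C<1$ percolates [4].

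Gori, Michelangeli, Defenu and Trombettoni [5] measured $C_c(\sigma)$ and the exponents $\eta$ and $\nu$ by Monte Carlo simulation. Their finding $\eta=2-\sigma$ has since been proved by Hutchcroft [6,7] and by Bäumler and Berger [8], and further exponents and scaling relations are established in [9].

Much less is known about the threshold. The data of [5] approach Schulman's lower bound $1/[2\zeta(1+\sigma)]$ [2] as $\sigma\to0$, and they approach $1$ as $\sigma\to1$. The closest rigorous work is that of Amit [10], who obtained explicit upper bounds. For small $\sigma$ these place $C_c/\sigma$ between $1/2$ and $1$. Near $\sigma=1$ they are far from the data: at $\sigma=0.9$ they give $1-C_c\ge7\times10^{-23}$, against a measured value of $0.336$.

The point $\sigma=1$ is described heuristically by the kink-gas renormalization group (RG) of Anderson, Yuval and Hamann [11]. Kosterlitz [12] extended it to $\sigma<1$ and Cardy [13] to Potts chains, and its $q\to1$ limit was used in [5] to predict $\nu$. The flow equations below are therefore known. Our contribution is to derive them for percolation, to compute their initial condition, and to prove that their separatrix locates the true threshold. At the other end we close the factor of two left by [10] and obtain corrections to every order.

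Section II states the results. Section III introduces the observables and bounds their higher-order correlations, and Section IV derives the flow. Sections V and VI treat the thresholds near $\sigma=1$ and $\sigma=0$. Section VII contains the comparison with simulations and the conclusions. Two finite-size criteria and the analysis of the flow are in the appendices.

## II. The model

Each pair of sites of $\mathbb Z$ at distance $r\ge1$ is joined by an open bond, independently, with probability
$$p_r=C/r^{1+\sigma},\qquad 0<C\le1 .$$
The threshold $C_c(\sigma)$ is the infimum of the values of $C$ for which there is an infinite cluster.

Consider the flow
$$\dot v=2Y^2-1,\qquad \dot Y=Y(v-Y).\tag{1}$$
It has a saddle at $v=Y=1/\sqrt2$. The stable manifold of the saddle meets the ray $v=2Y>0$ at a single point, which we call $(a_*,a_*/2)$. Appendix B shows that $1.026<a_*<1.030$.

**Theorem 1.** *As $\sigma\uparrow1$,*
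$$C_c(\sigma)=1-\big(a_*+o(1)\big)\sqrt{1-\sigma}.$$

**Theorem 2.** *As $\sigma\downarrow0$, $C_c(\sigma)$ has an asymptotic expansion to all orders in powers of $\sigma$. With $\gamma_E$ the Euler constant,*
$$2\zeta(1+\sigma)\,C_c(\sigma)=1+\frac{\pi^2}{12}\sigma^2+\Big(\zeta'(2)-\gamma_E\zeta(2)+\tfrac{11}4\zeta(3)\Big)\sigma^3+O(\sigma^4).\tag{2}$$

We use the Harris, BK and tree-graph inequalities, Russo's formula [14,15], the bounds $1/[2\zeta(1+\sigma)]\le C_c<1$, and two further published results.

* **(NS)** [3]. In site–bond percolation on $\mathbb Z$, fix the bond probabilities $p_j$, $j\ge2$, with $\lim j^2p_j>1$. There is an infinite cluster if $p_1$ and the site density are close enough to $1$.
* **(Hu)** [7, Theorem 1.4]. If $\sigma<1$ and bonds are open with probability $1-e^{-\beta J_r}$, where $J_r\asymp r^{-1-\sigma}$, then the critical two-point function is $\asymp|x|^{\sigma-1}$. The constants may depend on $\sigma$.

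Let $\omega_\ell$ be the graph of open bonds of length at most $\ell$, and let $\chi_\ell$ be its mean cluster size. Put
$$\varepsilon=1-\sigma,\qquad\delta=\sqrt\varepsilon,\qquad\beta_r=Cr^{\varepsilon},$$
so that $p_r=\beta_r/r^2$. The symbols $K$ and $O(\cdot)$ involve absolute constants only, while $K_M$ and $O_M(\cdot)$ may depend on $M$. In Sections III–V, scales $\ell,L$ and scale ratios $M$ are powers of $2$.

## III. Observables

### A. Holes and cuts

The *pattern* of a set $A\subset\mathbb Z$ at scale $\ell$ is its partition by the clusters of $\omega_\ell$. It is *trivial* if it has one class. There are two elementary *defects*:

* the *hole* at $x$, with classes $\{x\}$ and $A\setminus\{x\}$;
* the *cut* at a gap between consecutive points of $A$, whose classes are the points on either side of the gap.

A pattern is *simple* if it is trivial, a hole or a cut. Simplicity is preserved when we pass to a subset or merge classes. A pattern is *split* if two of its classes have at least two points each. It is *tangled* if it is split and not simple.

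Being non-simple, or tangled, is always witnessed by a subset of at most five points. This is clear if there are three classes. If there are only two, the pattern contains a subpattern $abab$ or $abba$.

Fix $R=400$ and define, with connections taken in $\omega_\ell$,
$$g_\ell(r)=P(0\not\leftrightarrow r),\qquad h_\ell=P(0\not\leftrightarrow j\ell\ \text{ for all }0<|j|\le R),$$
$$k_\ell=P\big(\{-\ell,0,\ell,2\ell\}\text{ is cut at its middle gap}\big),\qquad y_\ell=k_\ell/e .$$
The function $g_\ell(r)$ is subadditive in $r$ and decreasing in $\ell$.

We say that **$H(\ell,\rho)$ holds** if $\beta_\ell\le2\beta_*$ and $g_m(r)\le\rho$ for all scales $m\le\ell$ and all $1\le r\le2m$. Here $\beta_*$ is an absolute constant fixed in Appendix A, and $\rho$ is always below a small absolute constant. The condition implies $1-C\le\rho$ and $h_\ell,k_\ell\le\rho$. It also implies $H(M\ell,M\rho)$, as long as $\beta_{M\ell}\le 2\beta_*$.

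For a finite set $A$ with minimal spacing $\Delta$ let $w_\ell(A)=\max\{1,(\ell/\Delta)^{1/8}\}$. Define
$$Z_\ell=\sup_A\frac{P(A\text{ is not simple})}{w_\ell(A)},\qquad Z^*_\ell=\sup_A\frac{P(A\text{ is tangled})}{w_\ell(A)},$$
with suprema over sets of at most five points and diameter at most $80R\ell$. For any set $N$ of such diameter, the two probabilities are at most $Z_\ell\Phi(N)$ and $Z_\ell^*\Phi(N)$, where $\Phi(N)=|N|^5w_\ell(N)$.

### B. Locality

A *grid* is a translate of $\ell\mathbb Z$. A *crossing* of an interval $I$ is an $\omega_\ell$-path inside $I$ from its first $\ell$ sites to its last $\ell$ sites.

**Lemma 1.** *Assume $H(\ell,\rho)$. For each interval $I$, the following statements fail with probability at most $K\rho^4$.*

*(a) Any two connected sites of $I$ are connected within distance $32\ell$ of $I$.*

*(b) If $I$ has length $R\ell$ and endpoints on a given grid, then $I$ contains two connected grid points, and every cluster with sites on both sides of $I$ contains a grid point of $I$.*

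By (a), the patterns in up to four intervals more than $64\ell$ apart are independent, up to an error $K\rho^4$ in total variation.

*Proof.* Let $U_\ell(I)$ be the event that $I$ has two crossings not connected inside $I$. Let $u_\ell$ be its probability when $I$ has $8\ell$ sites. A crossing of $I$ contains a crossing of each subinterval of $8\ell$ sites, so $P(U_\ell(I))\le u_\ell^{\,j}$ if $I$ has at least $8j\ell$ sites.

Suppose that $U_\ell$ fails in two intervals $I_-$ and $I_+$. Then connected sites between them are connected inside the convex hull of $I_-\cup I_+$. Indeed, an excursion beyond $I_\pm$ crosses it twice and can be short-circuited there.

We show that $u_\ell\le K\rho$. For $\ell\le4$ the event requires a closed nearest-neighbour bond, so the bound holds. Now let $I$ have $64\ell$ sites. Let $J$ be its central $16\ell$ sites and $I_\pm$ its outermost $16\ell$ sites on each side.

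Mark the two ends of $J$, and all endpoints in $J$ of open bonds with length in $(\ell,8\ell]$. The marks are independent of $\omega_\ell$ and their mean number is at most $K$. They are therefore all connected in $\omega_\ell$, except with probability $K\rho$. If $U_\ell$ also fails in $J$ and $I_\pm$, they are connected inside $I$, and every $\omega_\ell$-crossing of $J$ is attached to them. Any $\omega_{8\ell}$-crossing of $I$ visits a mark or contains an $\omega_\ell$-crossing of $J$. Hence $u_{8\ell}\le K\rho+3u_\ell^2$, and the bound follows by induction.

Part (a) follows from the short-circuit argument, with intervals of $32\ell$ sites on each side of $I$.

For (b), take four subintervals of length $32\ell$, with grid endpoints, $65\ell$ apart. Except with probability $K\rho^4$, the event $U_\ell$ fails in all four, and in at least one of them the endpoints are connected. Any cluster crossing that subinterval contains its endpoints. ∎

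### C. Adding longer bonds

Let $L=M\ell$ and assume $H(L,\rho)$. Call an open bond *new* if its length lies in $(\ell,L]$.

Let $A$ be a set of at most five *probes*, of diameter at most $80RL$. Choose a grid such that each probe is on the grid or at least $\ell/20$ away from it. Let $W$ be the smallest interval with grid endpoints that contains the $33L$-neighbourhood of the convex hull of $A$.

The *marked set* $V$ consists of the grid, the probes, and the endpoints of the new bonds contained in $W$. It is independent of $\omega_\ell$. Patterns of subsets of $V$ are taken at scale $\ell$. Write
$$N_j(z)=V\cap[z-jR\ell,\,z+jR\ell],\qquad J_z=[z-40R\ell,\,z+40R\ell],\qquad\Phi_z=\Phi(N_{40}(z)).$$
Call two marked points a *broken pair* if they are at most $2R\ell$ apart, at least one is in $W$, and they are not connected in $\omega_\ell$. We need four facts.

**(F1)** Except with probability $K\rho^4$, the pattern of $A$ at scale $L$ is obtained from that of $V\cap W$ by adding the new bonds in $W$. This is Lemma 1(a) at scale $L$.

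**(F2)** Except with probability $K_M\rho^4$, Lemma 1(b) holds for all grid intervals within distance $40R\ell$ of $W$. Then the pattern of $V\cap W$ is generated by its unbroken pairs at distance at most $2R\ell$, because two connected points farther apart are connected to a grid point between them.

**(F3)** $E\big[|N_{40}(z)|^4\Phi_z^2\big]\le K\,w_\ell(A\cap J_z)^2$.

To see this, note that one given site is an endpoint of a new bond with probability at most $K/\ell$, and two given sites with probability at most $K/\ell^2$. The number of new bonds touching $J_z$ has bounded moments. Now use Cauchy–Schwarz together with $w_\ell^4\le1+\sum_{x\ne x'}(\ell/|x-x'|)^{1/2}$.

**(F4)** If $J_z$ lies in the hull of $A$, the probability that no new bond jumps over it is at most
$$\exp\Big(-\sum_{\ell<r\le L}(r-80R\ell-1)_+\,p_r\Big)\le KM^{-\beta_\ell}.$$
This event is independent of $N_{40}(z)$.

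The position $z_d$ of a defect $d$ is the site of the hole, or the left end of the gap. We consider only defects with $z_d\in W$. Let $E_d$ be the event that $N_5(z_d)$ has the pattern $d$. Two distinct defects within $2R\ell$ of each other cannot both occur.

Call a grid point $z\in W$ *bad* if $N_{20}(z)$ is not simple. On the event (F2), one of the following cases holds.

1. **No point is bad.** Every broken pair inside $W$ is then broken by a defect $d$ for which $E_d$ occurs. These defects are more than $12R\ell$ apart, since otherwise two of them would be visible in one $N_{20}(z)$. The pattern of $V\cap W$ is their superposition: the holes are singletons, and the other classes are the stretches between cuts.
2. **Some $z$ is bad, and some broken pair is not contained in $N_{30}(z)$.**
3. **Some $z$ is bad, and all broken pairs lie in $N_{30}(z)$.** The marked points of $W$ to the left of $J_z$ are then mutually connected, and so are those to its right.

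**Lemma 2.** *There is an absolute $M_0\ge128$ with the following properties.*

*(a) $H(\ell,\rho)$ implies $Z^*_\ell\le Z_\ell\le K\rho^2$.*

*(b) If $L=M_0\ell$ and $H(L,\rho)$ holds, then*
$$Z_L^*\le\tfrac14Z^*_\ell+K(\rho k_\ell+\rho^4+1/\ell).$$

*(c) In the setting of (b), if the probes are on the grid, then $V\cap W$ is tangled with probability at most $K(Z^*_\ell+\rho k_\ell+\rho^4)$.*

*Proof.* (a) Suppose that $A$ is not simple at scale $L$. In case 1 there must be at least two defects. In cases 1 and 2 we therefore find two neighbourhoods, more than $64\ell$ apart, with non-trivial patterns. A neighbourhood $N$ is non-trivial with probability at most $|N|\rho$, so these cases have probability at most $K_M\rho^2$.

In case 3 the pattern of $A$ is simple unless one of two things happens.

* $J_z$ contains two probes. Then $w_\ell(A)\le KM^{-1/8}w_L(A)$.
* $J_z$ contains one probe, lies in the hull of $A$, and is not jumped by a new bond. By (F4) this costs a factor $KM^{-1/2}$.

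At most $K$ grid points $z$ are concerned, and each is bad with conditional probability at most $Z_\ell\Phi_z$. By (F3),
$$Z_L\le KM^{-1/8}Z_\ell+K_M\rho^2 .$$
Fix $M=M_0$ so large that the first coefficient is at most $1/8$. For $\ell\le M_0$, a non-simple pattern needs two closed nearest-neighbour bonds, so $Z_\ell\le K\rho^2$. Induction proves (a).

(c) We first show that on (F2), if $V\cap W$ is split, then so is some $N_{20}(z)$. Otherwise each $N_{20}(z)$ has exactly one class with two or more points. For neighbouring $z$ these classes belong to the same cluster, because the overlap contains a connected pair. Every non-singleton class of $V\cap W$ contains an unbroken pair, so it belongs to that cluster too. Thus $V\cap W$ is not split.

If $N_{20}(z)$ is split, then $N_{40}(z)$ is either tangled or a cut. In the second case four consecutive grid points show the event defining $k_\ell$. Given $V$, the set $N_{20}(z)$ is therefore split with probability at most $Z^*_\ell\Phi_z+Kk_\ell$.

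Now let $V\cap W$ be tangled and $N_{20}(z)$ split. If some broken pair is not contained in $N_{30}(z)$, Lemma 1 supplies a further factor $\rho$. The total probability of this alternative is at most
$$K_M\big(\rho Z^*_\ell\,w_\ell(A)+\rho k_\ell+\rho^4\big).$$
If there is no such pair, $N_{40}(z)$ must be tangled, since otherwise $V\cap W$ would be simple. Summing over $z$ proves (c).

(b) Except with probability $K_M/\ell$, no probe is an endpoint of a new bond. A probe that is a singleton in $V\cap W$ then stays a singleton when the new bonds are added. So if $A$ is tangled at scale $L$, then $V\cap W$ is tangled. We use the two alternatives in the proof of (c) and treat the second exactly as case 3 in (a). This gives
$$Z_L^*\le(KM^{-1/8}+K_M\rho)Z^*_\ell+K_M(\rho k_\ell+\rho^4+1/\ell),$$
and (b) follows, after enlarging $M_0$ if necessary. ∎

**Lemma 3.** *Assume $H(\ell,\rho)$. Let $N$ have diameter at most $10R\ell$. Let $d$ be a hole, or a cut at a gap of length $r\le2\ell$, with at least one further point of $N$ on each side. Then*
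$$P(N\text{ has pattern }d)=\begin{cases}h_\ell+O(\rho^2\Phi(N))&\text{for a hole,}\\ k_\ell\, r/\ell+O(Z^*_\ell\Phi(N))&\text{for a cut.}\end{cases}$$
*Moreover,*
$$g_\ell(r)=2h_\ell+k_\ell r/\ell+O(\rho^2)\quad(\ell\le r\le2\ell),\qquad \max_{r\le2\ell}g_\ell(r)\le4h_\ell+3k_\ell+K\rho^2.\tag{3}$$

*Proof.* Add points to $N$, none of them in the gap. The event changes only if the enlarged set is non-simple (for a hole) or tangled (for a cut). So, up to the stated errors, we may add the points $z_d\pm20R\ell$ and then delete all other points that do not define $d$.

The resulting probability does not depend on $N$. For a hole, comparison with $N=\{j\ell:|j|\le R\}$ identifies it with $h_\ell$.

For a cut call it $\kappa(r)$, defined for $r\le4\ell$. Inserting a point in the gap gives
$$|\kappa(r)+\kappa(s)-\kappa(r+s)|\le KZ_\ell^*\,w_\ell(\{0,r,r+s\}).$$
The function $G(r)=\kappa(r)-k_\ell r/\ell$ obeys the same bound, and $G(\ell)=O(Z_\ell^*)$. For $r\in[\ell,2\ell]$ we obtain $2G(r)=G(r')+O(Z^*_\ell)$, where $r'\in[\ell,2\ell]$ is $2r-\ell$ or $2r-2\ell$. Taking suprema gives $G=O(Z^*_\ell)$ on $[\ell,2\ell]$. For $r<\ell$, compare $G(r)$ with $G(r+\ell)-G(\ell)$.

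The first relation in (3) follows by taking $N=\{-\ell,0,r,r+\ell\}$. The second follows from it and from $g_\ell(r)\le g_\ell(\ell)+g_\ell(\ell+r)$. ∎

## IV. The renormalization step

**Proposition 4.** *Let $L=M\ell$ with $M,\ell\ge2$. Assume $H(L,\rho)$, $|\beta_\ell-1|\le\rho$ and $\varepsilon\le\rho^2$, with $\rho$ small in terms of $M$. Then*
$$h_L=h_\ell+y_\ell^2\ln M+\mathcal E,\qquad y_L=y_\ell\big[1-(\beta_\ell-1-2h_\ell+y_\ell)\ln M\big]+\mathcal E,\tag{4}$$
*where $\mathcal E$ denotes terms of the form $O(\rho^2)+O_M(\rho^3+\rho/\ell)$.*

The constant in $O(\rho^2)$ does not depend on $M$. The terms carrying $\ln M$ therefore dominate it when $M$ is large.

*Proof.* Write $h,k,y,\beta$ for the values at scale $\ell$. Take the probes $0$ and $r\in\{L,2L\}$, with the grid $\ell\mathbb Z$. Let $F$ be the indicator that the probes are still disconnected after the new bonds in $W$ are added to the pattern of $V\cap W$. By (F1), $g_L(r)=EF+O(\rho^4)$.

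*Step 1: expansion in defects.* Let $F(d)$ and $F(d,d')$ be the values that $F$ would take if the pattern consisted of these defects only. Put
$$m(d,d')=F(d,d')-F(d)-F(d'),$$
$$X=\sum_d1_{E_d}F(d)+\sum_{\{d,d'\}}1_{E_d}1_{E_{d'}}\,m(d,d').$$
The second sum runs over pairs more than $12R\ell$ apart. We always have $|X|\le K_M$.

In case 1 with at most two defects, $F=X$. Case 1 with three or more defects, and case 2, have probability $O_M(\rho^3)$ by Lemmas 1 and 2(a) and (F3).

In case 3 we have $|F-X|\le K$. Both $F$ and $X$ vanish unless $z$ is *exposed*, meaning that $J_z$ contains a probe, or lies between the probes and is not jumped by a new bond. By (F3) and (F4),
$$\sum_zE\big[|N_{40}(z)|\,\Phi_z\,;\ z\text{ exposed}\big]\le K+KM\cdot M^{-\beta}\le K.\tag{5}$$
So case 3 contributes $O(\rho^2)$, and $EF=EX+\mathcal E$.

Next, condition on the new bonds and apply Lemma 3. We replace $P(E_d)$ by $h$ for a hole, and by $k/\ell$ times the length of the gap for a cut. In the first sum the error is $O(\rho^2)$ by (5), since $F(d)=1$ forces the grid point nearest to $d$ to be exposed. In the second sum the probabilities factorize by Lemma 1, and the error is $O_M(\rho^3)$.

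Equivalently, every nearest-neighbour bond $c$ now carries a cut of weight $k/\ell$. We may also assume that the endpoints of new bonds are distinct from each other and from the probes. This fails with probability $O_M(1/\ell)$, and the resulting error is of type $\mathcal E$.

*Step 2: one defect.* Holes contribute $2h$, one for each probe. A cut $c$ matters if it lies in $[0,r]$ and no new bond passes over it. The latter event has probability
$$S=\prod_{\ell<s\le L}(1-p_s)^s=\frac1M\big[1-(\beta-1)\ln M+O_M(\rho^2+1/\ell)\big].$$
Single cuts therefore contribute $(kr/L)\,[1-(\beta-1)\ln M]+\mathcal E$.

*Step 3: pairs containing a hole.* For two holes, $m=0$ unless they are the two probes, which gives $O(\rho^2)$. A hole at a probe together with a cut has $m=-F(c)$, which again gives $O(\rho^2)$.

A hole at another point $x$ and a cut $c\subset[0,r]$ have $m=1$ precisely when a single new bond passes over $c$ and $x$ is one of its endpoints. Otherwise $m=0$. The mean number of such $x$ is
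$$2S\sum_{\ell<s\le L}\frac{sp_s}{1-p_s}=\frac2M\big[\ln M+O(1)+O_M(\rho+1/\ell)\big].$$
Discarding the points $x$ within $13R\ell$ of $c$ changes this by $O(1/M)$. These pairs contribute $(kr/L)\,2h\ln M+\mathcal E$.

*Step 4: two cuts.* Cuts $c<c'$ at distance $s$ divide the line into a left, a middle and a right part. Let $\mathcal A$, $\mathcal B$ and $\mathcal D$ be the events that no new bond joins left to middle, middle to right, and left to right, respectively. They are independent.

There are $\min(j,s)$ bonds of length $j$ between the left and middle parts. For $\ell\le s\le L$ this gives, up to factors $1+O_M(\rho+1/\ell)$,
$$P(\mathcal A)=P(\mathcal B)=\frac{\ell}{es}\,e^{s/L},\qquad P(\mathcal D)=\frac{S}{P(\mathcal A)}=\frac sL\,e^{1-s/L}.$$
For $s>L$ we have $P(\mathcal A)=P(\mathcal B)=S$, and $\mathcal D$ is certain.

In each case below $m$ has a fixed sign. The separation condition can thus be sandwiched between $s>11R\ell$ and $s>13R\ell$, and the choice affects only the $O(\rho^2)$ term.

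If both cuts lie in $[0,r]$, then $F(c,c')=1_{\mathcal D\cap(\mathcal A\cup\mathcal B)}$, so $m=-1_{\mathcal A\cap\mathcal B\cap\mathcal D}$. The contribution is
$$-\Big(\frac k\ell\Big)^2\sum_s(r-s)\,S\,P(\mathcal B)=-\frac{kr}L\,y\ln M+\mathcal E .$$

If $c$ is to the left of $0$ and $c'\subset[0,r]$, then $F(c,c')=1_{\mathcal B\cap(\mathcal A\cup\mathcal D)}$, so $m=1_{\mathcal A\cap\mathcal B\cap\mathcal D^c}$. Together with its mirror image, this case contributes
$$2\Big(\frac k\ell\Big)^2\sum_{s\le L}s\,P(\mathcal A)^2\big(1-P(\mathcal D)\big)=2y^2\ln M+\mathcal E .$$
For all other positions, $m=0$.

Collecting terms,
$$g_L(r)=2(h+y^2\ln M)+\frac{kr}L\big[1-(\beta-1-2h+y)\ln M\big]+\mathcal E .$$
Comparing with (3) at $r=L$ and $r=2L$ proves (4). ∎

**Propagation of the hypothesis.** In Proposition 4, $H(L,\rho)$ may be replaced by
$$H(\ell,\rho)\quad\text{and}\quad4h_\ell+3k_\ell\le0.9\rho,\tag{6}$$
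provided that $\rho+1/\ell$ is small in terms of $M$. Indeed, $H(L,M\rho)$ holds in any case. Applying the proposition with $M\rho$ and each ratio $M'\le M$ shows that $h$ and $k$ change by $O_M(\rho^2+\rho/\ell)$ up to scale $L$. Then (3) gives $H(L,\rho)$.

**Proposition 5.** *Fix $a>0$ and set $C=1-a\delta$. Let $(v,Y)$ solve (1) on $[0,T]$, starting from $(a,a/2)$. For every $\theta>0$ there is an $\ell_0$ such that, for small $\delta$, all scales $\ell\ge\ell_0$ with $t=\delta\ln\ell\le T$ satisfy*
$$\big|y_\ell/\delta-Y(t)\big|+\Big|h_\ell/\delta-\int_0^tY^2\Big|\le\theta .$$
*Moreover $H(\ell,B(t)\delta)$ holds, where*
$$B(t)=1+3a+4\int_0^tY^2+9\max_{[0,t]}Y .$$

*Proof.* We first compute the initial condition. At a fixed scale $m$, two closed nearest-neighbour bonds in a bounded region have probability $O(\delta^2)$. A single closed bond disconnects the chain exactly when no other bond passes over it. As $\delta\to0$, the latter event has probability tending to
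$$\prod_{r=2}^m(1-r^{-2})^r=\frac1{2m}\Big(1+\frac1m\Big)^m .$$
Hence
$$h_m=O(\delta^2),\qquad k_m=\frac{a\delta}2\Big(1+\frac1m\Big)^m+o(\delta),\qquad \max_{r\le2m}g_m(r)\le ea\delta+o(\delta).$$
In particular $y_{\ell_0}/\delta=a/2+O(a/\ell_0)+o(1)$.

Take $\rho=b\delta$ with $b=2(B(T)+a+T)$. For $t\le T$ we have $\beta_\ell-1=\delta(t-a)+O(\delta^2)$, with a constant depending on $a$ and $T$. So (4) is an Euler scheme for $(h/\delta,y/\delta)$, with time step $\delta\ln M$, for the system
$$\dot\eta=Y^2,\qquad\dot Y=Y(a-t+2\eta-Y).$$
With $v=a-t+2\eta$ this system is (1).

As long as the scheme stays close to the solution, (6) holds and the next step is justified. The errors $\mathcal E/\delta$, summed over all steps, are at most
$$Kb^2T/\ln M+K_M\big(b^3T\delta+b/\ell_0\big).$$
Choose $M$ large, then $\ell_0$ large, then $\delta$ small, and apply the discrete Gronwall inequality. Intermediate scales are reached by one last step with a smaller ratio. The statement about $H$ follows from (3). ∎

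## V. Critical thresholds close to $\sigma=1$

The flow is a good approximation only for bounded times, so its two outcomes must still be converted into statements about the infinite chain. This is done by two criteria, proved in Appendix A.

**Lemma 6.** *There is an absolute $K_1$ such that, for each $B\ge1$ and all sufficiently small $\delta$, the following holds. If some scale $\ell\ge\delta^{-4}$ satisfies $H(\ell,B\delta)$ and $\beta_\ell\ge1+K_1^2B\delta$, then there is an infinite cluster.*

**Lemma 7.** *Let $n=5R$, and let $q_\ell$ be the probability that an interval of $n\ell$ sites has no $\omega_\ell$-crossing. For each $c>0$ there is $c'>0$ such that the following holds. If $\varepsilon\le c'$ and some $\ell\ge2$ satisfies $\beta_\ell\le1+c'$ and $q_\ell\ge c$, then the mean cluster size is finite.*

Appendix B establishes the following dichotomy for the solution of (1) started at $(a,a/2)$.

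* For $a<a_*$ the solution is global, $Y$ is bounded, and $\int_0^\infty Y^2<\infty$.
* For $a>a_*$, $Y$ increases to infinity in finite time, and $v/Y\to2$.

*Proof of Theorem 1.* Let $C=1-a\delta$.

**The case $a<a_*$.** Here $B=\sup_tB(t)$ is finite. Choose $T>a+K_1^2B+1$. For small $\delta$, Proposition 5 verifies the hypotheses of Lemma 6 at the largest scale below $e^{T/\delta}$. Hence $C_c\le1-a\delta$.

**The case $a>a_*$.** Choose $T$ so close to the blow-up time that $Y(T)>a+T+11$ and $v(T)/Y(T)\in(1.9,2.1)$. Define
$$Q_\ell=\frac{2h_\ell-(\beta_\ell-1)}{y_\ell}.$$
Since $2\int_0^TY^2=v(T)-a+T$, Proposition 5 gives, at the largest scale below $e^{T/\delta}$,
$$y_\ell\ge(a+T+10)\delta,\qquad \tfrac32\le Q_\ell\le3,\qquad|\beta_\ell-1|\le y_\ell,\qquad H(\ell,20y_\ell).\tag{7}$$

We claim that (7) persists until $y_\ell$ reaches a small absolute constant $y_0$. It implies $h_\ell\le2y_\ell$, and hence (6) with $\rho=20y_\ell$. Choose an absolute $M$ large, and then $y_0$ small, so that $|\mathcal E|\le y_\ell^2(\ln M)/100$ in (4). This is possible because $\ell\ge\delta^{-2}$.

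Since also $\varepsilon\le y_\ell^2/100$, one step gives
$$y_{M\ell}-y_\ell\ge\tfrac13y_\ell^2\ln M,\qquad Q_{M\ell}-Q_\ell=y_\ell\ln M\,\big[2-Q_\ell(Q_\ell-1)+\vartheta\big],$$
with $|\vartheta|\le\frac12$. The bracket is positive near $Q=3/2$ and negative near $Q=3$, and the steps are small. So $Q$ stays in $[3/2,3]$.

Furthermore, $1/y$ drops by at least $\frac14\ln M$ at each step. The whole process therefore stays within $\ln\ell\le(T+1)/\delta$, where $|\beta_\ell-1|\le(a+T+2)\delta\le y_\ell$. This proves the claim.

We thus reach a scale with $y_0\le y_\ell\le2y_0$ and $\beta_\ell\to1$ as $\delta\to0$. By Lemma 3, the grid in $[-2R\ell,2R\ell]$ is cut at the gap $(0,\ell)$ with probability $k_\ell-O(y_0^2)$. Apply Lemma 1(b) on both sides of the gap. With probability at least $y_0$, no cluster then has sites on both sides of $[-2R\ell,2R\ell]$.

Hence $q_\ell\ge y_0$, and Lemma 7 gives $C_c\ge1-a\delta$ for small $\delta$. Letting $a\to a_*$ from both sides proves the theorem. ∎

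## VI. Critical thresholds close to $\sigma=0$

We add the bonds in order of increasing length and follow the susceptibility, in the spirit of [9]. Put
$$F_n=\frac1{\chi_n}+2\sum_{r\le n}p_r,\qquad t_n=2\sum_{r>n}p_r .$$
For $C<1$ every $\chi_n$ is finite. Let $\tau_n$ be the two-point function of $\omega_n$ and let $T_n=\tau_n*\tau_n*\tau_n$.

Raise the probability $p$ of the bonds of length $n$ from $0$ to $p_n$. The differential inequalities of Aizenman and Newman [15] read
$$2\chi^2\big(1-T_n(n)\big)\le\frac{d\chi}{dp}\le2\chi^2 .$$
They follow from Russo's formula, using the BK inequality for the upper bound, and conditioning on one cluster followed by the tree-graph bound for the lower one. Integrate them and use $\sum_xT_n(x)=\chi_n^3$ to obtain
$$0\le F_n-F_{n-1}\le2p_nT_n(n),\qquad 0\le F_{2n}-F_n\le C\chi_{2n}^3/n.\tag{8}$$

**Lemma 8.** *For small $\sigma$ we have $C_c\le2\sigma$. At $C=C_c$, for all $n\ge1$,*
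$$0\le2\zeta(1+\sigma)C_c-F_n\le Kn^{-1/2}.$$

*Proof.* Take $\sigma\le1/8$ and $C=C_c$. Result (Hu) applies with $J_r=-\ln(1-p_r)$, whose critical point is $\beta=1$ because $C_c<1$. It gives $\chi_n\to\infty$ and $T_n(n)\to0$. Consequently $F_\infty=2\zeta(1+\sigma)C_c$ and
$$1/\chi_n=t_n-(F_\infty-F_n).$$
By (8), $\chi_n\le2/t_n$ for all $n$ beyond some value that depends on $\sigma$.

We remove this dependence by downward induction. Schulman's bound gives
$$t_m\ge(2C/\sigma)(2m)^{-\sigma}\ge m^{-\sigma}/4 .$$
If $\chi_m\le2/t_m$ for all $m>n$, then summing the second inequality of (8) over $n,2n,4n,\dots$ gives
$$F_\infty-F_n\le KCn^{3\sigma-1}.$$
For $\sigma$ below an absolute constant, the right side is at most $t_n/2$. Hence $\chi_n\le2/t_n$ as well, and the displayed bound holds for every $n\ge1$. Finally, $C/\sigma\le t_1\le2/\chi_1\le2$. ∎

*Proof of Theorem 2.* Write $\chi_n$ as a sum over the possible clusters of the origin, and allow complex $C$ and $\sigma$. Let $s=2\sum_{r\le n}|p_r|$.

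The trees with $j$ bonds that contain the origin have total absolute weight at most $(es)^j$. Given a spanning tree, summing over the states of the other bonds that touch it costs at most $e^{2s(j+1)}$. So $|\chi_n-1|\le\frac12$ when $s$ is small. It follows that, for a small absolute $c$, the function $F_n(C,\sigma)$ is analytic and bounded by $3$ in the polydisc
$$|C|,\,|\sigma|<c/\ln(2n).$$

Consider $F_{2n}-F_n$ on the polydisc belonging to $2n$, rescaled to unit radii. It is bounded by $6$ there, and by (8) it is at most $4/n$ on $[0,1)^2$.

Fix $j\ge1$ and let $x=\frac12n^{-1/(2j)}$. The Taylor polynomial of degree $2j-1$ is then $O_j(1/n)$ on $[0,x]^2$. By equivalence of norms on polynomials, its coefficients of degree $j$ are $O_j(n^{-1}x^{-j})=O_j(n^{-1/2})$. Undoing the rescaling costs a power of $\ln n$. Hence, along powers of two, the coefficient of $C^i\sigma^j$ in $F_n$ converges to a limit $f_{ij}$, with error $O_{i,j}(n^{-1/3})$.

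Now fix $N$ and choose a power of two $n\asymp\sigma^{-3N-3}$. Lemma 8 and Cauchy's estimates give
$$2\zeta(1+\sigma)C_c=\sum_{i+j\le N}f_{ij}C_c^i\sigma^j+O_N\big((\sigma\ln(1/\sigma))^{N+1}\big).\tag{9}$$
Since $N$ is arbitrary, the logarithm is removed by going one order further. The function $1/\zeta(1+\sigma)=\sigma-\gamma_E\sigma^2+\dots$ is analytic and vanishes at $0$. Iterating (9) therefore produces an asymptotic power series for $C_c$.

To compute its first terms, let $s_j=2\sum_{r\le n}p_r^j$ and
$$\Delta_n=6\sum_{m,m'\ge1,\ m+m'\le n}p_m\,p_{m'}\,p_{m+m'} .$$
The self-avoiding paths from the origin with one, two and three steps have total weights
$$s_1,\qquad s_1^2-s_2,\qquad s_1^3-2s_1s_2+s_3-\Delta_n .$$
In the inclusion–exclusion formula for $\chi_n$, the only other term of order $C^3$ comes from a direct bond paired with a two-step path. It equals $-\Delta_n$. Inverting the series gives
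$$F_n=1+s_2-s_3+2\Delta_n+O(C^4).$$
Since $\sum_{m,m'\ge1}[mm'(m+m')]^{-1}=2\zeta(3)$, equation (9) becomes
$$2\zeta(1+\sigma)C_c=1+\big(2\zeta(2)+4\zeta'(2)\sigma\big)C_c^2+22\,\zeta(3)\,C_c^3+O(\sigma^4).$$
Substituting $C_c=\frac\sigma2(1-\gamma_E\sigma)+O(\sigma^3)$ gives (2). ∎

## VII. Conclusions

We have determined the threshold curve at both of its ends. It leaves $\sigma=0$ along Schulman's bound, with relative correction $\pi^2\sigma^2/12$. It reaches $C=1$ with a square-root cusp of amplitude $a_*$.

The table compares the leading formulas, with their error terms dropped, with the simulations of [5].

| $\sigma$ | Quantity | Formula | Monte Carlo [5] |
|---|---|---|---|
| 0.05 | $C_c$ | 0.0243487 | 0.0243486(7) |
| 0.10 | $C_c$ | 0.047695 | 0.047685(8) |
| 0.85 | $(1-C_c)/\sqrt{1-\sigma}$ | 1.028 | 1.068 |
| 0.90 | $(1-C_c)/\sqrt{1-\sigma}$ | 1.028 | 1.062 |
| 0.95 | $(1-C_c)/\sqrt{1-\sigma}$ | 1.028 | 1.051 |

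Several questions are not settled here. Theorem 1 comes without a rate of convergence, and we do not claim that the series of Theorem 2 converges. The unstable eigenvalue of (1), multiplied by $\delta$, is $(\sqrt{17}-1)\sqrt{(1-\sigma)/8}$, which is the leading prediction for $1/\nu$ in [5]. Proving that prediction would require control of differences between nearby trajectories, which we have not attempted.

## Appendix A: Finite-size criteria

### Proof of Lemma 6

By (NS), there is an $\eta_0>0$ such that the site–bond model with $p_j=1-e^{-2/j^2}$ for $j\ge2$ percolates whenever $p_1$ and the site density are at least $1-\eta_0$. Fix $\beta_*\ge256$ with $e^{-\beta_*/128}\le\eta_0$.

*Step 1: recursions.* Let $L=M_0\ell$, assume $H(L,\rho)$, and put $\mathcal R=Z^*_\ell+\rho k_\ell+\rho^4+1/\ell$. We claim that
$$k_L\le M_0^{1-\beta_\ell}k_\ell+K\mathcal R,\qquad h_L\le h_\ell+K\mathcal R.\tag{A1}$$
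In contrast with (4), these errors contain no term of order $h_\ell^2$.

For the first inequality use the probes $-L,0,L,2L$. As in Lemma 2(b), the event defining $k_L$ forces $V\cap W$ to be split, apart from an event of probability $K(\rho^4+1/\ell)$. By Lemma 2(c) we may assume that $V\cap W$ is a cut. This cut must lie in $[0,L]$, with no new bond passing over it. Lemma 3 and (F3) then give $k_L\le M_0Sk_\ell+K\mathcal R$, where $S\le M_0^{-\beta_\ell}(1+K/\ell)$.

For the second, suppose that the event defining $h_L$ occurs and the event defining $h_\ell$ does not. Except with probability $K\rho^4$, one of the pairs $\{jL,(j+1)L\}$, $j=1,3,5,7$, is connected in $\omega_\ell$. The pattern of $\ell\mathbb Z\cap[-RL,RL]$ is then split. It is not a cut, because the class of $0$ contains neither $L$ nor $-L$. So it is tangled, and Lemma 2(c) applies.

*Step 2: iteration.* Set $\rho=K_1B\delta$, $\kappa=K_1\rho$ and $\ell_j=\ell M_0^j$. Continue until $\beta_{\ell_j}\ge\beta_*$. This takes $O(\delta^{-2})$ steps, so the errors $\rho^4+1/\ell_j$ add up to $o(\delta)$.

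Let $X_j=k_{\ell_j}+2KZ^*_{\ell_j}$, with $K$ the constant in (A1). Then $X_0\le B\delta+o(\delta)$. If $K_1$ is large and $H(\ell_{j+1},\rho)$ holds, (A1) and Lemma 2(b) give
$$X_{j+1}\le(1-\kappa/2)X_j+O(\rho^4).$$
Therefore, as long as $H$ holds,
$$k_{\ell_j}\le B\delta+o(\delta),\qquad\rho\sum_jk_{\ell_j}\le\frac{2B\delta}{K_1}+o(\delta),\qquad\sum_jZ^*_{\ell_j}\le\frac{KB\delta}{K_1}+o(\delta).$$
For large $K_1$, (A1) now gives $h_{\ell_j}\le2B\delta$. By (3),
$$\max_{r\le2\ell_j}g_{\ell_j}(r)\le12B\delta\le\rho/M_0 .$$
This gives $H(\ell_{j+1},\rho)$ and closes the induction.

*Step 3: comparison with a site–bond model.* We have reached a scale $\ell$ with $H(\ell,\rho)$ and $\beta_\ell\ge\beta_*$. Divide $\mathbb Z$ into blocks of $128\ell$ sites. Call a block *good* if one of its internal clusters contains at least $32\ell$ of its central $64\ell$ sites. By Lemma 1(a) and Markov's inequality, blocks are good with probability $1-O(\rho)$, and they are independent.

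Choose such a set of sites in each good block. The sets in two blocks $j$ apart are joined by a direct bond, independently of everything else, with probability at least
$$1-\exp\big[-\beta_*(32\ell)^2/(256j\ell)^2\big]=1-e^{-\beta_*/(64j^2)} .$$
For small $\delta$, (NS) yields an infinite cluster. ∎

### Proof of Lemma 7

Step 2 below adapts the renormalization inequality of Duminil-Copin, Garban and Tassion [16, Lemma 2], which goes back to the mechanism of [4]. The constants $c_i$ depend only on $c$.

Put $c_1=c^2e^{-10(2n+1)}$. We use only scales up to $N\ell$, where $N=N(c)$. By taking $c'$ small at the end, we may assume that $\sigma\ge0.6$ and $\beta_m\le1+c_1^2/2$ on all these scales. Then $2\sum_{r>m}p_r\le5/m$. A given set of $s$ sites therefore touches no open bond longer than $m$ with probability at least $e^{-10s/m}$.

*Step 1: small clusters.* The cluster of a site stays within distance $n\ell$ of it with probability at least $c_1$. Indeed, it suffices that the two adjacent intervals of $n\ell$ sites are not crossed, and that no open bond longer than $\ell$ touches this region.

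*Step 2: $q$ stays bounded below.* Let $m\ge\ell$ and $L=Mm$. Let $I$ have $nL$ sites, and choose $M/4$ disjoint intervals $J$ of $nm$ sites in its central third. Let $\mathcal L_J$ be the set of bonds with length in $(m,L]$ that touch $J$ or jump over it.

Let $G_J$ be the event that both of the following hold.

* $J$ has no $\omega_m$-crossing.
* After $\mathcal L_J$ is deleted, the cluster of each endpoint of each open bond of $\mathcal L_J$ stays within distance $n\ell$ of that endpoint.

On $G_J$ the interval $I$ has no $\omega_L$-crossing. Such a crossing would have to use a bond of $\mathcal L_J$, and the clusters of these bonds stay within distance $L+n\ell$ of $J$.

Condition on the states of $\mathcal L_J$ and apply the Harris inequality. Since $\sum_{b\in\mathcal L_J}p_b\le\beta_L(\ln M+n)$,
$$P(G_J)\ge q_m\prod_{b\in\mathcal L_J}\big(1-(1-c_1^2)p_b\big)\ge c_2M^{-1+c_1^2/2}q_m .$$
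Also $P(G_J\cap G_{J'})\le q_m^2$ for $J\ne J'$. Choose $M$ with $c_2M^{c_1^2/2}\ge8$. Then
$$q_L\ge\max\{2q_m-M^2q_m^2,\ c_2q_m/M\}.$$
It follows that $q_m\ge c_3=\min\{c,c_2M^{-3}\}$ at all scales $m=\ell M^j\le N\ell$.

*Step 3: the origin is rarely in a long cluster.* Let $D\ge n+1$ be a power of $M$, and take the scales $m=\ell D,\dots,\ell D^i$. At each of them require the following.

* The interval $[m,(n+1)m)$ and its mirror image have no $\omega_m$-crossing.
* No open bond longer than $m$ has its endpoint nearest to the origin in the region $(n+1)m/D\le|x|<(n+1)m$.

These events are independent for different scales, and each has probability at least some $c_4>0$. Each confines the cluster of the origin to $|x|<(n+1)m$, unless an open bond longer than $m$ touches $|x|<(n+1)m/D$. That has probability at most $K/D$.

So the cluster leaves $[-x_0,x_0]$, where $x_0=(n+1)\ell D^i$, with probability at most
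$$\theta=(1-c_4)^i+Ki/D .$$
This can be made arbitrarily small by choosing first $i$ and then $D$.

*Step 4: conclusion.* At a scale $L=\ell M^j$,
$$\chi_L\le2x_0+1+\sum_{x\ne0}\min\big\{\theta,\ (1-c_3)^{\lfloor(|x|-1)/(nL)\rfloor}\big\}.$$
Take $\theta$ small and then $L/x_0$ large, so that $\chi_L\le L/10$. This fixes $N$. We then have $2\chi_L\sum_{r>L}p_r\le\frac12$. Decomposing paths at the bonds longer than $L$ and using the BK inequality bounds the full mean cluster size by $2\chi_L$. ∎

## Appendix B: The separatrix

Set $v=(1+\xi)/\sqrt2$ and $Y=(1-z)/\sqrt2$. The branch of the stable manifold with $z>0$ solves
$$(\xi+z)\frac{d\xi}{dz}=4z+\frac{2z^2}{1-z},\qquad \xi=bz+\frac{2z^2}{3b+2}+\dots,\qquad b=\frac{\sqrt{17}-1}2 .$$
The function $\xi$ is increasing. Thus $a_*=\sqrt2\,(1-z_*)$, where $z_*$ is the root of $\xi(z)+2z=1$.

For $\xi=bz+cz^2$, the left side of the differential equation equals
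$$4z+c(3b+2)z^2+2c^2z^3 .$$
On $(0,0.28]$ this is smaller than the right side for $c=0.299$ and larger for $c=0.41$. These two parabolas therefore enclose the separatrix. It follows that $0.2722<z_*<0.2745$, and hence $1.026<a_*<1.030$.

Let $(v_*,Y_*)$ be the trajectory starting at $(a_*,a_*/2)$. It satisfies $a_*/2\le Y_*<1/\sqrt2<v_*$. For another value of $a$, put $\varphi=v-v_*$ and $\psi=\ln(Y/Y_*)$. Then
$$\dot\varphi=2Y_*^2(e^{2\psi}-1),\qquad\dot\psi=\varphi-Y_*(e^\psi-1).$$
Both $\varphi$ and $\psi$ start with the sign of $a-a_*$. While they keep this sign, $|\varphi|$ increases, and $|\psi|$ increases whenever it is below a constant determined by $\varphi(0)$. Hence they keep the sign, and $|\varphi|$ grows at least linearly.

If $a<a_*$, then $Y\le Y_*$, the solution is global, and $v\to-\infty$. Since $\dot Y\le vY$, we get $\int_0^\infty Y^2<\infty$.

If $a>a_*$, then $v>1/\sqrt2$ at all times. At a point with $v=Y$ we would have $\dot v-\dot Y>0$, so $v>Y$ throughout and $Y$ is increasing. Also $v\to\infty$ at the end of the interval of existence, which forces $Y\to\infty$.

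In the time $\tau=\int Y\,dt$, the ratio $Q=v/Y$ satisfies
$$\frac{dQ}{d\tau}=2-Y^{-2}-Q(Q-1),\qquad\frac{d\ln Y}{d\tau}=Q-1 .$$
Thus $1<Q\le2$, so $\tau\to\infty$ and $Q\to2$. Eventually $\dot Y\ge Y^2/2$, and the blow-up time is finite. This proves the dichotomy used in Section V, and also the uniqueness of $a_*$.
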